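\documentclass[12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\cB{\mathcal{B}}
\def\cU{\mathcal{U}}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\begin{document}

\title{Lattice points in generic smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 11P21; Secondary 11L07, 58A20}
\keywords{Lattice points, exponential sums, jets, generic domains}

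\begin{abstract}
Colin de Verdi\`ere proved that for $n\leq 7$ the lattice point remainder of a
generic smooth domain in $\RR^n$ is $O(\lambda^{n-2+2/(n+1)})$. We remove the
restriction on the dimension and obtain a smaller exponent for every $n\geq 8$.
Our exponent is below $n-2$ when $n\geq 12$, and it is $n-(1+o(1))\log_2n$ for
large $n$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $D\subset\RR^n$ be a compact domain with smooth boundary. The number of
integer points in the dilate $\lambda D$ is asymptotic to $\lambda^n\vol(D)$,
and the lattice point problem asks for the size of the difference. We allow
translations as well, and put
$$R_D(\lambda):=\sup_{y\in\RR^n}
\big|\#\big(\ZZ^n\cap(\lambda D+y)\big)-\lambda^n\vol(D)\big|.$$
One always has $R_D(\lambda)=O(\lambda^{n-1})$, and a flat piece of the boundary
can prevent any improvement. If $D$ is convex with positive Gaussian curvature,
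then the classical estimate of Hlawka \cite{hlawka} is
\begin{equation}\label{classical}
R_D(\lambda)=O\big(\lambda^{n-2+\frac{2}{n+1}}\big).
\end{equation}
For such domains M\"uller \cite{muller} and Guo \cite{guo} lowered the exponent
to $n-2+\frac1n+O(n^{-2})$. For ellipsoids with $n\geq 5$, G\"otze \cite{gotze}
reached the exponent $n-2$. This is optimal for the ball, so positivity of the
curvature cannot give more.

Without convexity the curvature vanishes somewhere, and it continues to do so
after a small perturbation. Nevertheless, Colin de Verdi\`ere \cite{CdV} showed
in 1977 that for $n\leq 7$ the exponent in (\ref{classical}) is valid for the
dilates of a generic domain (see also \cite[Chapter 6]{AGV}). His proof needs
uniform estimates for the Fourier transform of the domain near the caustics.
These rest on the classification of the critical points which occur in generic
families with at most six parameters, and this is the source of the restriction
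on $n$. Varchenko \cite{varchenko} obtained estimates in all dimensions after
averaging over motions of the domain. As far as we know, it has remained open
whether (\ref{classical}) holds for an open dense set of domains when $n\geq 8$.

We show that it does, and that much more is true. Fix a compact smooth
$n$-dimensional manifold with boundary $M$, and let $\Emb(M,\RR^n)$ be the space
of its smooth embeddings in $\RR^n$, with the $C^{\infty}$ topology. By a
\emph{domain} we mean the image of such an embedding. All estimates below are
for $\lambda\geq 2$, with constants depending on the domain.

\begin{theorem}\label{main}
For every $n\geq 8$ there are a number $\theta_n$ and an open dense subset
$\cU\subseteq\Emb(M,\RR^n)$, invariant under $\GL_n(\RR)$, such that
\begin{equation}\label{formula1}
R_D(\lambda)=O\big(\lambda^{n-1-\theta_n}\log\lambda\big)
\end{equation}
whenever $D=\iota(M)$ with $\iota\in\cU$. We may take
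$$\theta_8=\tfrac56,\quad\theta_9=\tfrac78,\quad\theta_{10}=\tfrac{15}{16},
\quad\theta_{11}=1,\quad\theta_n\geq\tfrac{15}{14}\ \text{ for }n\geq 12,$$
and $\theta_n\geq q$ for every positive integer $q$ such that $n>2^qq(q+4)$.
\end{theorem}

Since $\cU$ is invariant under $\GL_n(\RR)$, the same set works for all lattices
in $\RR^n$. It is defined by an explicit rank condition on the jets of the
boundary (see Theorem~\ref{criterion} below).

\begin{corollary}\label{cor0}
For every $n\geq 8$, the estimate {\rm (\ref{classical})} holds for an open
dense set of domains in $\RR^n$.
\end{corollary}

Thus the theorem of Colin de Verdi\`ere is true in all dimensions. In large
dimension, a generic domain has a smaller remainder than the ball.

\begin{corollary}\label{cor1}
If $n\geq 12$, then $R_D(\lambda)=O(\lambda^{\alpha_n})$ for an open dense set
of domains, where $\alpha_n<n-2$ and
$$\alpha_n\leq n-\log_2n+2\log_2\log_2n+O(1).$$
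\end{corollary}

The proof makes no use of the Fourier transform of the domain or of the
classification of singularities. We write the boundary locally as a graph, and
we estimate the resulting exponential sums by the differencing method of Weyl
and van der Corput (see \cite{GK}). In \cite{muller} and \cite{guo} this method
is applied on the Fourier side, to the support function of a convex body. That
differencing gives a saving proportional to the number of variables, when a
multilinear form is sufficiently nondegenerate, is the principle behind Birch's
theorem \cite{birch}. In our situation the required nondegeneracy fails only in
a subset of the jet space whose codimension is quadratic in $n$. A generic
boundary, having dimension $n-1$, avoids this subset altogether.

The three statements above are proved in \S1. In \S2 we apply them to
star-shaped domains and discuss how far the exponents can be improved.

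\section{Proof of the main result}

We put $m=n-1$ and $e(t)=\exp(2\pi it)$, and we write $A\lesssim B$ for
$A=O(B)$. We denote by $Q_{\delta}$ the cube $[-\delta,\delta]^r$, the dimension
$r$ being clear from the context. If $\psi$ is a smooth function on an open
subset of $\RR^m$, then $d^k\psi(x)$ is its $k$th derivative at $x$, viewed as a
symmetric $k$-linear form.

Let $q$, $s$ and $\rho$ be positive integers with $s,\rho\leq m$. Given a
symmetric $(q+2)$-linear form $A$ on $\RR^m$, we call a subspace
$U\subseteq\RR^m$ \emph{good} for $A$ if
\begin{equation}\label{good}
\rank A(u_1,\ldots,u_q,\,\cdot\,,\,\cdot\,)\geq\rho
\quad\text{for all }u_1,\ldots,u_q\in U\smallsetminus\{0\}.
\end{equation}
We say that a point $p\in\partial D$ is \emph{nondegenerate of type}
$(q,s,\rho)$ if there is a basis $v_1,\ldots,v_n$ of $\RR^n$ with the following
property. In the coordinates
$$(x,z)\longmapsto p+x_1v_1+\ldots+x_mv_m+zv_n,$$
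the domain is given near $p$ by $z\leq\psi(x)$ for a smooth function $\psi$, and
$\RR^s\times\{0\}$ is good for $d^{q+2}\psi(0)$. The vectors $v_1,\ldots,v_m$
are not required to be tangent to $\partial D$.

It is enough to check (\ref{good}) for unit vectors, and these form a compact
set. Therefore the above property is preserved by small changes of the basis, of
the point, and of the embedding. It is also preserved when the $v_i$ are
multiplied by positive numbers. This has two consequences. First, we may always
choose $v_1,\ldots,v_n$ in $\ZZ^n$. Second, since $\partial M$ is compact, the
set
$$\cU(q,s,\rho)\subseteq\Emb(M,\RR^n)$$
of embeddings for which every boundary point is nondegenerate of type
$(q,s,\rho)$ is open. It is clearly invariant under $\GL_n(\RR)$.

\begin{theorem}\label{criterion}
Suppose that $\rho<2s$ and that every point of $\partial D$ is nondegenerate of
type $(q,s,\rho)$. Then $R_D(\lambda)=O(\lambda^{n-1-\theta}\log\lambda)$, where
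\begin{equation}\label{theta}
\theta=\theta(q,s,\rho):=\min\left\{\frac{\rho}{2^{q+1}},\
\frac{(q+1)s\rho}{2^q(2s+q\rho)+s\rho}\right\}.
\end{equation}
\end{theorem}

We start with a standard form of van der Corput's second derivative test. We
include the proof because we need the uniformity of the constant.

\begin{lemma}\label{second}
Fix $r\geq 1$, $\delta>0$ and $C\geq 1$. Let $\varphi$ be a smooth real function
on $Q_{2\delta}\subset\RR^r$ with $|\det\Hess\varphi|\geq 1/C$, whose
derivatives of orders $2,\ldots,r+3$ are bounded by $C$. Let $a$ be a smooth
function supported in $Q_{\delta}$, with $\|a\|_{C^{r+3}}\leq C$. Then for all
$\lambda\geq 1$, $T>0$ and $\xi\in\RR^r$ we have
$$\Big|\sum_{x\in\xi+\ZZ^r}a(x/\lambda)\,e\big(T\varphi(x/\lambda)\big)\Big|
\lesssim\lambda^r\big((T/\lambda^2)^{r/2}+T^{-r/2}\big),$$
with a constant depending only on $r$, $\delta$ and $C$.
\end{lemma}

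\begin{proof}
The assertion is trivial for $T\leq 1$, so let $T\geq 1$. Using a partition of
unity with a bounded number of terms, we may assume that $a$ is supported in a
ball in $Q_{2\delta}$, with center $x_0$, on which
$|\nabla\varphi(x)-\nabla\varphi(x')|\gtrsim|x-x'|$. By Poisson summation, the
sum is at most $\lambda^r\sum_{k\in\ZZ^r}|I_k|$ in absolute value, where
$$I_k=\int a(x)\,e\big(T\varphi(x)-\lambda k\cdot x\big)\,dx.$$
We have
$$|I_k|^2\leq\int\Big|\int a(x+u)\overline{a(x)}\,
e\big(T\varphi(x+u)-T\varphi(x)\big)\,dx\Big|\,du.$$
The phase of the inner integral has gradient $\gtrsim T|u|$, and its derivatives
of orders $1,\ldots,r+2$ are $\lesssim T|u|$. Integrating by parts $r+1$ times,
we see that the inner integral is $\lesssim(1+T|u|)^{-r-1}$. Hence
$|I_k|\lesssim T^{-r/2}$ for all $k$.

Let $d_k=|\lambda k-T\nabla\varphi(x_0)|$. If $d_k\geq C_1T$ for a large enough
constant $C_1$, then the phase of $I_k$ has gradient at least $d_k/2$, and its
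higher derivatives are $\lesssim d_k$. In this case integration by parts gives
$|I_k|\lesssim d_k^{-r-1}$. For $j\geq 0$, the number of $k$ with
$d_k\leq 2^jC_1T$ is $\lesssim 2^{jr}(1+T/\lambda)^r$. Summing over $j$, we get
$$\sum_k|I_k|\lesssim T^{-r/2}(1+T/\lambda)^r,$$
which proves the lemma.
\end{proof}

We next estimate the exponential sums attached to a nondegenerate point. We put
$$\kappa:=\frac{s\rho}{2^q(2s+q\rho)},$$
so the second term in (\ref{theta}) is equal to $(q+1)\kappa/(1+\kappa)$.

\begin{proposition}\label{sums}
Suppose that $\rho<2s$. Let $\psi$ be a smooth real function near $0\in\RR^m$
such that $\RR^s\times\{0\}$ is good for $d^{q+2}\psi(0)$. Then there is
$\delta>0$ such that
\begin{equation}\label{eq1}
\Big|\sum_{x\in\xi+\ZZ^m}a(x/\lambda)\,e\big(h\lambda\psi(x/\lambda)\big)\Big|
\lesssim\|a\|_{C^{m+3}}\,\lambda^m\left(\lambda^{-\rho/2^{q+1}}
+\Big(\frac{|h|}{\lambda^{q+1}}\Big)^{\kappa}\right),
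\end{equation}
uniformly for smooth $a$ supported in $Q_{\delta}$, $\lambda\geq 1$, $|h|\geq 1$
and $\xi\in\RR^m$.
\end{proposition}

\begin{proof}
We first choose $\delta$. Consider the symmetric matrices
$$d^{q+2}\psi(0)(w_1,\ldots,w_q,\,\cdot\,,\,\cdot\,),$$
where $w_1,\ldots,w_q$ are unit vectors in $\RR^s\times\{0\}$. A real symmetric
matrix of rank $r$ has a nonzero principal minor of size $r$. By compactness,
there is $c_0>0$ such that each of our matrices has a principal minor of size
$\geq\rho$ and of absolute value $\geq 2c_0$. There is then $c_1>0$ such that
this minor remains $\geq c_0$ in absolute value when the matrix is changed by at
most $c_1$ in norm. We take $\delta$ so small that $\psi$ is defined near
$Q_{(2q+2)\delta}$, and that replacing $0$ by any point of this cube changes
each of the above matrices by at most $c_1$.

We may assume that $\|a\|_{C^{m+3}}=1$ and, after conjugating, that $h>0$. We
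may also assume that $h\leq\lambda^{q+1}$, since otherwise (\ref{eq1}) is
trivial. Let $F(x)$ be the summand in (\ref{eq1}), and let $S=\sum_xF(x)$. For a
function $G$ on $\xi+\ZZ^m$ we put $\Delta_uG(x)=G(x+u)\overline{G(x)}$.

Fix an integer $H$ with $1\leq H\leq\lambda$, and let $P$ be the set of
$u\in\ZZ^s\times\{0\}$ whose coordinates are less than $H$ in absolute value. If
$G$ is supported in $\lambda Q_{\delta}$, then we apply the Cauchy--Schwarz
inequality to the sum over $x$ in
$$H^s\sum_xG(x)=\sum_x\ \sum_{v\in\{1,\ldots,H\}^s\times\{0\}}G(x+v).$$
As only $O(\lambda^m)$ values of $x$ contribute, we obtain
$$\Big|\lambda^{-m}\sum_xG(x)\Big|^2\lesssim
H^{-s}\sum_{u\in P}\Big|\lambda^{-m}\sum_x\Delta_uG(x)\Big|.$$
The function $\Delta_uG$ is again supported in $\lambda Q_{\delta}$. We can
therefore iterate, using Cauchy--Schwarz in the variables $u$ at each step, to
get
\begin{equation}\label{eq2}
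|\lambda^{-m}S|^{2^q}\lesssim H^{-qs}\sum_{u_1,\ldots,u_q\in P}
\Big|\lambda^{-m}\sum_x\Delta_{u_1}\cdots\Delta_{u_q}F(x)\Big|.
\end{equation}
The terms in which some $u_i$ is zero contribute $O(H^{-s})$.

Suppose now that all $u_i$ are nonzero, and let $w_i=u_i/|u_i|$. We may assume
that $u_i/\lambda\in Q_{2\delta}$ for all $i$, since otherwise the corresponding
term vanishes. By the fundamental theorem of calculus,
$$\Delta_{u_1}\cdots\Delta_{u_q}F(x)
=a_u(x/\lambda)\,e\big(T\varphi_u(x/\lambda)\big),
\qquad T=h\lambda^{1-q}|u_1|\cdots|u_q|,$$
where $a_u$ is a product of $2^q$ translates of $a$ and $\overline{a}$,
supported in $Q_{\delta}$, and
$$\varphi_u(X)=\int_{[0,1]^q}d^q\psi\Big(X+\frac1{\lambda}\sum_it_iu_i\Big)
(w_1,\ldots,w_q)\,dt.$$
The function $\varphi_u$ is defined on $Q_{2\delta}$. The derivatives of $a_u$
and $\varphi_u$ of order $\leq m+3$ are bounded independently of $u$ and
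$\lambda$. By the choice of $\delta$, one principal minor of $\Hess\varphi_u$,
of some size $r\geq\rho$, has absolute value $\geq c_0$ on all of $Q_{2\delta}$.

We apply Lemma~\ref{second} in the corresponding $r$ variables, and sum
trivially over the others. If $1\leq T\leq\lambda^2$, then since $r\geq\rho$ we
deduce
\begin{equation}\label{eq3}
\Big|\lambda^{-m}\sum_x\Delta_{u_1}\cdots\Delta_{u_q}F(x)\Big|
\lesssim(T/\lambda^2)^{\rho/2}+T^{-\rho/2}.
\end{equation}
For the other values of $T$, this bound is trivial.

Since $\rho/2<s$, we have
$\sum_{u\in P\smallsetminus\{0\}}|u|^{-\rho/2}\lesssim H^{s-\rho/2}$. Hence
(\ref{eq2}) and (\ref{eq3}) give
\begin{equation}\label{eq4}
|\lambda^{-m}S|^{2^q}\lesssim H^{-s}
+\Big(\frac{hH^q}{\lambda^{q+1}}\Big)^{\rho/2}
+\Big(\frac{hH^q}{\lambda^{q-1}}\Big)^{-\rho/2}.
\end{equation}
By taking integer parts, we see that (\ref{eq4}) holds for every real
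$H\in[1,\lambda]$. We choose $H=\max\{H_1,H_2\}$, where
$$H_1=(\lambda^{q+1}/h)^{\rho/(2s+q\rho)}\quad\text{and}\quad
H_2=\lambda h^{-1/q}.$$
Our assumptions on $h$ and $\rho$ imply $1\leq H_1\leq\lambda$ and
$H_2\leq\lambda$.

The first term on the right of (\ref{eq4}) is at most
$H_1^{-s}=(h/\lambda^{q+1})^{2^q\kappa}$. The second one is equal to $H_1^{-s}$
if $H=H_1$, and to $\lambda^{-\rho/2}$ if $H=H_2$. The third one is at most
$\lambda^{-\rho/2}$, because $H\geq H_2$. Taking roots of order $2^q$, we obtain
(\ref{eq1}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
By a partition of unity, it is enough to show that
\begin{equation}\label{eq5}
\sum_{k\in\ZZ^n\cap(\lambda D+y)}w\Big(\frac{k-y}{\lambda}\Big)
=\lambda^n\int_Dw+O(\lambda^{m-\theta}\log\lambda),
\end{equation}
uniformly in $y$, when $w\geq 0$ is a smooth function supported either in the
interior of $D$ or in a sufficiently small neighbourhood of a point
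$p\in\partial D$. In the first case Poisson summation gives (\ref{eq5}) with
error $O(1)$.

In the second case, choose $v_1,\ldots,v_n\in\ZZ^n$ as in the definition of
nondegeneracy. The lattice $\ZZ^n$ is the union of $|\det(v_1,\ldots,v_n)|$
cosets of $\sum_i\ZZ v_i$, and this number is also the Jacobian of our change of
coordinates. It is therefore enough to prove, in the coordinates $(x,z)$ and
uniformly in $(\xi,\zeta)\in\RR^m\times\RR$, that
$$N:=\sum_{x\in\xi+\ZZ^m}\
\sum_{\substack{z\in\zeta+\ZZ\\ z\leq\lambda\psi(x/\lambda)}}
w\Big(\frac x{\lambda},\frac z{\lambda}\Big)
=\lambda^n\int_{z\leq\psi(x)}w\,dx\,dz+O(\lambda^{m-\theta}\log\lambda).$$
We may assume that $w$ is supported in $Q_{\delta}\times\RR$, with $\delta$
given by Proposition~\ref{sums}.

Fix smooth functions $\eta_{\pm}\colon\RR\to[0,1]$ which are equal to $1$ on
$(-\infty,-1]$ and to $0$ on $[1,\infty)$, and such that
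$\eta_-\leq{\mathbf 1}_{(-\infty,0]}\leq\eta_+$. Let
$\epsilon=\lambda^{-\theta}$. Since $w\geq 0$, we have $N_-\leq N\leq N_+$,
where
$$N_{\pm}=\sum_{x\in\xi+\ZZ^m}\ \sum_{z\in\zeta+\ZZ}
w\Big(\frac x{\lambda},\frac z{\lambda}\Big)\,
\eta_{\pm}\Big(\frac{z-\lambda\psi(x/\lambda)}{\epsilon}\Big).$$
Poisson summation in $z$ gives
\begin{equation}\label{eq6}
N_{\pm}=\sum_{h\in\ZZ}e(h\zeta)\sum_{x\in\xi+\ZZ^m}
a_h(x/\lambda)\,e\big(-h\lambda\psi(x/\lambda)\big),
\end{equation}
where
$$a_h(X)=\int_{\RR}w\Big(X,\psi(X)+\frac t{\lambda}\Big)\,
\eta_{\pm}\Big(\frac t{\epsilon}\Big)\,e(-ht)\,dt.$$

Consider first the term $h=0$. Every derivative of $a_0$ is $O(\lambda)$, so by
Poisson summation in $x$ this term is
$$\lambda^m\int a_0+O(1)
=\lambda^n\int_{z\leq\psi(x)}w\,dx\,dz+O(\epsilon\lambda^m).$$

For $h\neq 0$ we integrate by parts $j\geq 1$ times in $t$. A term in which
$\eta_{\pm}$ is differentiated has size $O(\epsilon^{-j})$ and is supported in
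$|t|\leq\epsilon$. The remaining term has size $O(\lambda^{-j})$ and is
supported in an interval of length $O(\lambda)$. The same holds after
differentiating in $X$, and so
$\|a_h\|_{C^{m+3}}\lesssim|h|^{-j}\epsilon^{1-j}$. Using this for $j=1$ and for
$j=J+1$, where $J>\kappa$ is a fixed integer, we get
$$\|a_h\|_{C^{m+3}}\lesssim|h|^{-1}(1+\epsilon|h|)^{-J}.$$
By Proposition~\ref{sums}, the terms with $h\neq 0$ in (\ref{eq6}) contribute
\begin{align*}
&\lesssim\lambda^m\sum_{h\geq 1}\frac{1}{h(1+\epsilon h)^J}
\left(\lambda^{-\rho/2^{q+1}}+\Big(\frac h{\lambda^{q+1}}\Big)^{\kappa}\right)\\
&\lesssim\lambda^m\left(\lambda^{-\rho/2^{q+1}}\log\lambda
+\lambda^{-\kappa(q+1-\theta)}\right).
\end{align*}
The definition of $\theta$ gives $\theta\leq\rho/2^{q+1}$ and
$\theta\leq\kappa(q+1-\theta)$. Hence both $N_+$ and $N_-$ satisfy the required
estimate, and therefore so does $N$.
\end{proof}

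It remains to decide when $\cU(q,s,\rho)$ is dense. Let $V=\RR^m$. We identify
the symmetric $k$-linear forms on $V$ with the linear functions on $\Sym^kV$.
Denote by
$$\cB=\cB(q,s,\rho)\subseteq(\Sym^{q+2}V)^*$$
the semialgebraic set of forms which have no good subspace of dimension $s$. We
call the triple $(q,s,\rho)$ \emph{admissible} if $\cB$ has codimension greater
than $m$.

\begin{lemma}\label{codim}
The triple $(q,s,\rho)$ is admissible if
\begin{equation}\label{eq7}
\binom{m-\rho+2}{2}>m+q(s-1).
\end{equation}
For $m=7$, the triple $(1,5,4)$ is also admissible.
\end{lemma}

\begin{proof}
Let $c=m-\rho+1$. The form $A(u_1,\ldots,u_q,\,\cdot\,,\,\cdot\,)$ has rank less
than $\rho$ if and only if its kernel contains a subspace $K$ of dimension $c$.
This means that $A$ vanishes on
$$u_1\cdots u_q\cdot K\cdot V\subseteq\Sym^{q+2}V.$$
As $\Sym V$ is a domain, for nonzero $u_i$ this subspace has the same dimension
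as $K\cdot V$, namely $\binom{c+1}{2}+c(m-c)$.

Fix a nonzero subspace $U\subseteq V$. The lines spanned by $u_1,\ldots,u_q\in U$
and the subspace $K$ depend on $q(\dim U-1)+c(m-c)$ parameters. It follows that
the set of forms for which $U$ is not good has codimension at least
\begin{equation}\label{eq8}
\binom{c+1}{2}-q(\dim U-1).
\end{equation}
Taking $\dim U=s$, we obtain the first assertion.

Suppose now that $m=7$ and $(q,s,\rho)=(1,5,4)$, so $c=4$. Fix two subspaces $U$
and $U'$ of dimension $5$ with $\dim(U\cap U')=3$. By (\ref{eq8}), the forms for
which $U\cap U'$ is not good have codimension at least $10-2=8$. If $A$ is any
other element of $\cB$, then $A$ vanishes on $uKV+u'K'V$ for some subspaces $K$
and $K'$ of dimension $4$, and some nonzero vectors $u\in U$ and $u'\in U'$.
These vectors are not proportional, since $U\cap U'$ is good for $A$.

Each of $uKV$ and $u'K'V$ has dimension $22$. By unique factorization, an
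element of their intersection has the form $uu'v$, where $v\in V$ satisfies
$u'v\in KV$ and $uv\in K'V$. Since $\Sym(V/K)$ is a domain, $u'v\in KV$ implies
that $u'\in K$ or $v\in K$, and similarly for $K'$. We distinguish two cases.

If $u'\not\in K$ or $u\not\in K'$, then the intersection has dimension at most
$4$, so $A$ satisfies at least $40$ independent linear conditions. The two lines
and the subspaces $K$ and $K'$ depend on at most $4+4+12+12=32$ parameters.
Hence these forms have codimension at least $8$.

If $u'\in K$ and $u\in K'$, then the intersection has dimension at most $7$, so
there are at least $37$ conditions. There are now at most $4+4+9+9=26$
parameters, and the codimension is at least $11$. We conclude that $\cB$ has
codimension at least $8$.
\end{proof}

\begin{lemma}\label{dense}
If $(q,s,\rho)$ is admissible, then $\cU(q,s,\rho)$ is dense in
$\Emb(M,\RR^n)$.
\end{lemma}

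\begin{proof}
Let $k=q+2$. For $1\leq i\leq n$, let $O_i\subset J^k(\partial M,\RR^n)$ be the
open set of $k$-jets whose composition with the projection along the $i$th
coordinate axis is the jet of a local diffeomorphism. These sets cover all jets
of immersions.

An element of $O_i$ determines the $k$-jet of a function $\psi$, which expresses
the $i$th coordinate in terms of the other $m$ coordinates. By taking $d^k\psi$
at the base point we get a smooth map
$$\pi_i\colon O_i\longrightarrow(\Sym^kV)^*.$$
This is a submersion, because adding terms of order $k$ to the $i$th component
of a jet adds an arbitrary form to $d^k\psi$.

The semialgebraic set $\cB$ is a finite union of submanifolds of codimension
greater than $m=\dim\partial M$, and hence so is each $\pi_i^{-1}(\cB)$. By
Thom's transversality theorem (see \cite[Chapter II, \S4]{GG}), the maps
$\partial M\to\RR^n$ whose $k$-jet extension is transverse to finitely many
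given submanifolds are dense. In our case transversality means that the jet
extension misses these submanifolds. Using a collar, we can extend any small
perturbation of $\iota\vert_{\partial M}$ to a small perturbation of $\iota$.
Thus for a dense set of embeddings the jets along the boundary avoid all the
$\pi_i^{-1}(\cB)$.

For such an embedding, the boundary is a graph over a coordinate hyperplane near
each of its points, and $d^k\psi$ has a good subspace $U$ of dimension $s$ at
that point. We take for $v_1,\ldots,v_m$ a basis of this hyperplane whose first
$s$ elements span $U$. For $v_n$ we take the remaining coordinate vector, with
the sign for which it points out of the domain. This shows that the point is
nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Among the finitely many admissible triples with $\rho<2s$ and $q\leq m$, we
choose one for which $\theta(q,s,\rho)$ is largest, and we put
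$\cU=\cU(q,s,\rho)$. This set is open and invariant, and it is dense by
Lemma~\ref{dense}. By Theorem~\ref{criterion}, it is enough to exhibit such
triples giving the values in the statement. Consider the following table.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
n&8&9&10&11&\geq 12\\ \hline
(q,s,\rho)&(1,5,4)&(1,7,4)&(1,6,5)&(1,10,5)&(1,10,6)\\
\theta(q,s,\rho)&5/6&7/8&15/16&1&15/14
\end{array}$$
The first triple is admissible by the last assertion of Lemma~\ref{codim}. For
the next three, (\ref{eq7}) reads $15>14$, $15>14$ and $21>19$. For the last one
it reads $\binom{m-4}{2}>m+9$, which holds for all $m\geq 11$. This also covers
the case $q=1$ of the final assertion.

Suppose now that $q\geq 2$ and $m\geq 2^qq(q+4)$, so in particular
$m\geq 8(q+1)$. Take $s=m$ and $\rho=\lceil m/2\rceil$. Since
$m-\rho+1\geq m/2$, we have
$$\binom{m-\rho+2}{2}>\frac{m^2}{8}\geq(q+1)m,$$
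so (\ref{eq7}) holds. Moreover, $\kappa$ is increasing in $\rho$, and therefore
\begin{equation}\label{eq9}
\frac{\rho}{2^{q+1}}\geq\frac{m}{2^{q+2}}\geq q\quad\text{and}\quad
\kappa\geq\frac{m}{2^q(q+4)}\geq q.
\end{equation}
The second inequality gives $(q+1)\kappa/(1+\kappa)\geq q$. Hence
$\theta(q,s,\rho)\geq q$, as required.
\end{proof}

\begin{remark}\label{families}
The argument also applies to families. If $\cB$ has codimension greater than
$m+\ell$, then the proof of Lemma~\ref{dense} shows that \emph{every} member of
a generic $\ell$-parameter family of embeddings lies in $\cU(q,s,\rho)$. For the
triples used at the end of the above proof, (\ref{eq8}) allows any
$\ell\leq m^2/8-(q+1)m$.
\end{remark}

\begin{proof}[Proof of Corollaries~\ref{cor0} and~\ref{cor1}]
The exponent in (\ref{classical}) is $n-1-\frac{n-1}{n+1}$. We have
$\frac56>\frac79$, $\frac78>\frac8{10}$ and $\frac{15}{16}>\frac9{11}$, while
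$\theta_n\geq 1$ for $n\geq 11$. This proves Corollary~\ref{cor0}.

For Corollary~\ref{cor1}, take $\alpha_n=n-1-\theta_n+\frac1{28}$, and note that
the largest $q$ with $2^qq(q+4)<n$ is $\log_2n-2\log_2\log_2n+O(1)$.
\end{proof}

\section{Star-shaped domains and the size of the exponent}

Let $f$ be a smooth positive function on $\RR^n\smallsetminus\{0\}$ which is
positively homogeneous of degree one, and put $f(0)=0$. The numbers $f(k)$, for
$k\in\ZZ^n$, are the eigenvalues of the translation invariant elliptic operator
with symbol $f$ on the torus $(\RR/2\pi\ZZ)^n$. The lattice point problem for
$D_f=\{f\leq 1\}$ is the problem of the remainder in Weyl's law for this
operator. We give the set of such $f$ the topology of $C^{\infty}(S^{n-1})$.

\begin{corollary}\label{cor2}
Let $n\geq 8$. For an open dense set of $f$ we have
$$\#\{k\in\ZZ^n\mid f(k)\leq\lambda\}
=\vol(D_f)\lambda^n+O(\lambda^{n-1-\theta_n}\log\lambda).$$
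For such $f$ there is a constant $C$ such that for every $\lambda\geq 2$, the
interval $[\lambda,\lambda+C\lambda^{-\theta_n}\log\lambda]$ contains a value of
$f$ on $\ZZ^n$.
\end{corollary}

\begin{proof}
A hypersurface close to $\partial D_f$ is again a radial graph, so it is equal
to $\partial D_g$ for some $g$ close to $f$. Hence the set of $f$ for which
every point of $\partial D_f$ is nondegenerate, of the type used in the proof of
Theorem~\ref{main}, is open and dense. This gives the first assertion. If $C$ is
large, then the increase of the main term over the given interval exceeds the
sum of the error terms at its endpoints, and the second assertion follows.
\end{proof}

Convexity with positive curvature is an open condition on $D_f$. Our bounds
therefore apply, in particular, to an open dense set of the convex bodies
considered in \cite{hlawka}, \cite{muller} and \cite{guo}. We turn now to lower
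bounds.

\begin{example}\label{ex1}
Let $F$ be a positive definite form of degree $k$ with rational coefficients,
and let $D=\{F\leq 1\}$. For large $\lambda$ there are $\gtrsim\lambda^n$
integer points with $\lambda^k\leq F\leq 2\lambda^k$, and $F$ takes only
$O(\lambda^k)$ values on them. The counting function of $D$ therefore has a jump
of size $\gtrsim\lambda^{n-k}$ between $\lambda$ and $2\lambda$, and
$R_D(\lambda)$ is not $o(\lambda^{n-k})$. For $k=2$ this shows that the ball
does not belong to $\cU$ when $n\geq 12$.
\end{example}

\begin{example}\label{ex2}
Fix an even $q\geq 2$, and take $s=m$ and $\rho=\lceil m/2\rceil$. By
(\ref{eq9}), $\theta(q,s,\rho)$ tends to $q+1$ when $n\to\infty$. We show that
as soon as this triple is admissible, $\theta$ cannot be replaced in
Theorem~\ref{criterion} by any number larger than $q+1$. In this sense that
theorem is asymptotically sharp.

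Let $k=q+2$, and consider the manifold of pairs $(F,p)$, where $F$ is a positive
definite real form of degree $k$ and $F(p)=1$. On the open subset where
$\partial_iF(p)\neq 0$, we write $\{F=1\}$ near $p$ as a graph over the $i$th
coordinate hyperplane, and we map $(F,p)$ to $d^k\psi$ as in the proof of
Lemma~\ref{dense}.

This map is a submersion. Indeed, let $G$ be a product of $k$ linear forms
vanishing at $p$. Replacing $F$ by $F+tG$ changes the term of order $k$ of
$\psi$ by $-tG/\partial_iF(p)$, restricted to the tangent hyperplane. By Euler's
identity this hyperplane is transverse to the line $\RR p$, so these
restrictions span all forms of degree $k$.

It follows that the pairs which are mapped to $\cB$ have codimension greater
than $m$, and their projection to the space of forms has measure zero. The forms
$F$ for which all points of $\{F=1\}$ are nondegenerate thus make up a nonempty
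open set. This set contains a form with rational coefficients, and
Example~\ref{ex1} shows that its remainder is not $o(\lambda^{n-1-(q+1)})$.
\end{example}

The last example concerns conditions on jets of a fixed order. It does not
suggest that the numbers $\theta_n$ are optimal, and we do not expect them to
be. Their logarithmic growth comes from the factor $2^q$ lost in (\ref{eq2}).

\begin{question}
Is there a constant $c>0$ such that for every $n$, we have
$R_D(\lambda)=O(\lambda^{(1-c)n})$ for an open dense set of domains in $\RR^n$\,?
\end{question}

\end{document}
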